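\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathscr F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\Kt}{\widetilde K}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The Polaron-Molecule Transition of an Impurity in a Fermi Gas with Contact Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent An impurity in an infinitely extended ideal Fermi gas in $\R^3$, at least as heavy as the fermions and coupled to them by a contact interaction of TMS type, is proved to undergo a sharp transition. Its ground state is a polaron with quasi-particle weight close to one at weak attraction, and a dressed molecule with weight exactly zero at strong attraction. For the weakly coupled two-channel model in two and three dimensions, the transition is shown to occur at a single point and to be of first order.
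\end{abstract}

\section{Introduction}\label{sec1}

The Fermi polaron consists of an ideal Fermi gas and one impurity that attracts the fermions by a zero-range force. It is among the models that motivate the derivation of TMS Hamiltonians from short-range potentials by Griesemer and Hofacker \cite{GH}. The central prediction about it is a sharp change of the ground state as the attraction grows \cite{PS,MC,PDZ}. At weak attraction the impurity should be a quasi-particle dressed by particle-hole pairs. At strong attraction it should bind exactly one fermion, and its quasi-particle weight should vanish identically. Experiments with cold atoms support this picture \cite{SWSZ,Ness}. In this paper we prove it in three dimensions, including the case of equal masses.

We work directly in infinite volume and at fixed total momentum $P$. Let $\FF$ be the antisymmetric Fock space over $L^2(\R^3)$, with annihilation operators $b_k$. Its vacuum $\Omega$ represents the Fermi sea with Fermi momentum $k_F$. The annihilation operators of the physical fermions are $c_k=b_k$ for $|k|>k_F$ and $c_k=b_{-k}^*$ for $|k|<k_F$. We set
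$$
\omega(k)=|k^2-k_F^2|,\qquad P_f=\dG(k),\qquad Q=\dG\big(\operatorname{sgn}(|k|-k_F)\big).
$$
The \emph{charge} $Q$ is the number of fermions in excess of the Fermi sea. If $m$ is the mass of the impurity in units of the fermion mass, and $m_r=m/(m+1)$, then the Hamiltonian with ultraviolet cutoff $\Lambda$ is
\begin{equation}\label{HLambda}
H_0(P)-u_\Lambda c_\Lambda^*c_\Lambda,\qquad H_0(P)=\frac{(P-P_f)^2}{m}+\dG(\omega),\qquad c_\Lambda=\int_{|k|<\Lambda}c_k\dd k.
\end{equation}
Here $u_\Lambda^{-1}=m_r(4\pi\Lambda-2\pi^2/a)$, and $a$ is the scattering length. In Section~\ref{sec2} the cutoff is removed by the usual construction of the TMS form. For $m\ge1$ and every $1/a\in\R$ this gives a semibounded self-adjoint operator $H(P)$ that commutes with $Q$. With $E=\inf\sigma(H(0))$, the \emph{quasi-particle weight} is
$$
Z=\|1_{\{E\}}(H(0))\Omega\|^2=\lim_{t\to\infty}\sprod{\Omega}{e^{-t(H(0)-E)}\Omega}.
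$$
For $a>0$ the impurity and one fermion form a dimer with binding energy $E_B=1/(m_ra^2)$. Let $\Psi_{\rm mol}$ be the unit vector proportional to $\int_{|k|>k_F}(k^2+a^{-2})^{-1}b_k^*\Omega\dd k$, which describes this dimer on top of the Fermi sea. We can now state the main theorem.

\begin{theorem}\label{theo1}
Let $m\ge1$. There are $r_0,C>0$, depending only on $m$, such that the following holds for $0<k_F|a|<r_0$.
\begin{enumerate}[label=(\roman*)]
\item For all $P\in\R^3$ and $j\in\Z$, the bottom of the spectrum of $H(P)$ on $\{Q=j\}$ equals $E$. It is a simple eigenvalue of $H(0)$, and it is not an eigenvalue of $H(P)$ for $P\neq0$.
\item If $a<0$, the normalized ground state $\Psi$ has charge $0$, and $Z\ge1-Ck_F|a|$.
\item If $a>0$, then $\Psi$ has charge $1$ and $|\sprod{\Psi_{\rm mol}}{\Psi}|^2\ge1-Ck_Fa$. The sector of charge $0$ contains no ground state, and $Z=0$.
\end{enumerate}
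\end{theorem}

\noindent\emph{Remarks:}
\begin{enumerate}
\item As a function of $1/(k_Fa)\in\R$, the weight $Z$ is positive on one half-line and zero on another. The two regimes are therefore not connected by an analytic crossover.
\item By (i), the phases cannot be told apart by comparing the energies of charge sectors. They differ in the sector in which the common infimum is attained.
\end{enumerate}

Part (iii) requires that the dimer cannot bind further fermions, however many are available. This is a statement about the system without Fermi sea, where $Q$ is the number of fermions.

\begin{theorem}\label{theo2}
Let $k_F=0$, $m\ge1$ and $a>0$. Then $H(P)\ge-E_B$ for all $P$ and any number of fermions.
\end{theorem}

Our method also gives the full phase diagram of the two-channel model, which describes a narrow Feshbach resonance \cite{TC}. Let $d\in\{2,3\}$, fix $\Lambda>k_F>0$, and let $\FF_\Lambda$ be the Fock space over $L^2(\{k\in\R^d:|k|<\Lambda\})$. On $\FF_\Lambda\oplus\FF_\Lambda$ we consider
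\begin{equation}\label{two}
H_\nu(P)=\begin{pmatrix}(P-P_f)^2/m&-g\,c_\Lambda^*\\-g\,c_\Lambda&(P-P_f)^2/(m+1)+\nu\end{pmatrix}+\dG(\omega).
\end{equation}
The second component describes a molecule with detuning $\nu$ and carries one extra unit of charge. We define $E(\nu)$ and $Z(\nu)$ as above, with $\Omega\oplus0$ in place of $\Omega$.

\begin{theorem}\label{theo3}
Let $m>0$. There is $C>0$ such that for all small $g>0$ there exists $\nu_c$, $|\nu_c|\le Cg^2$, with the following properties. For $\nu>\nu_c$ the operator $H_\nu(0)$ has a unique ground state, of charge $0$, and $Z(\nu)\ge1-Cg^2$. For $\nu<\nu_c$ it has a unique ground state, of charge $1$, and $Z(\nu)=0$. At $\nu_c$ there is one ground state of either kind, and the concave function $E$ has a kink:
$$
E'(\nu_c-)-E'(\nu_c+)\ge1-Cg^2.
$$
\end{theorem}

For the contact model we do not prove that the transition point is unique or that the transition is of first order, and we do not study the limit of finite boxes. The contact model in two dimensions, where a transition is predicted as well \cite{Parish}, remains open.

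To our knowledge, the transition has not been proved before. The evidence for it comes from trial states \cite{Chevy,MC,PDZ}, from diagrammatic Monte Carlo calculations \cite{PS} and, for heavy impurities, from a recent mean-field theory \cite{CDRS}. Griesemer and Linden showed in two dimensions that the polaron and molecule energies of the physics literature are upper bounds on the ground state energy \cite{GL2}, and Linden compared these bounds at strong coupling \cite{Linden}. The TMS form goes back to \cite{DFT,CDFMT}. Its stability uniformly in the particle number is due to Moser and Seiringer in three dimensions \cite{MS} and to Griesemer and Linden in two \cite{GL1}. The lower bound of \cite{MS} is $-E_B$ times a constant larger than one, and for $m=1$ it rests on a numerical optimization. Theorem~\ref{theo2} gives the sharp constant. For the spectrum in the case of two fermions see \cite{BMO}, and for energy estimates at positive density see \cite{MS2,LM}. The overlap with the free Fermi sea is known to vanish in the thermodynamic limit for a static impurity \cite{GKM}, and for a mobile one in one dimension \cite{Orso}. That recoil should prevent this orthogonality catastrophe for $d\ge2$ is an old phase space argument, see \cite{Rosch}. We make it rigorous for the dimer and for the bare impurity at once.

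Section~\ref{sec2} defines $H(P)$ and states an abstract infrared theorem. In Section~\ref{sec3} we prove Theorem~\ref{theo2} and verify the hypotheses of the infrared theorem, which is proved in Section~\ref{sec4}. Theorems~\ref{theo1} and~\ref{theo3} follow in Section~\ref{sec5}. Sums of unbounded operators and inequalities between them are meant in the sense of forms.

\section{The Hamiltonian and strategy of the proof}\label{sec2}

For large $\Lambda$, the form of \eqref{HLambda} is the minimum over $\xi\in\FF$ of
$$
h_{P,\Lambda}(\ph,\xi)=\sprod{\ph}{H_0(P)\ph}-2\Rea\sprod{\xi}{c_\Lambda\ph}+u_\Lambda^{-1}\|\xi\|^2.
$$
Let $z>0$ and $G_\Lambda=(H_0(P)+z)^{-1}c_\Lambda^*$. On vectors with finitely many excitations, $G_\Lambda$ converges strongly to an operator $G$. Let $\mathscr D$ consist of all $\ph=\ph_0+G\xi$, where $\ph_0\in D(H_0^{1/2})$ and $\xi\in D(H_0^{1/4})$ have finitely many excitations. We define
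\begin{equation}\label{defh}
\chi\ph:=\xi,\qquad h_P(\ph):=\lim_{\Lambda\to\infty}h_{P,\Lambda}(\ph_\Lambda,\xi),\qquad\ph_\Lambda=\ph_0+G_\Lambda\xi,
\end{equation}
and $H(P)$ is the operator associated with the closure of $h_P$. We explain next why these definitions make sense. Completing the square gives
\begin{equation}\label{square}
h_{P,\Lambda}(\ph_\Lambda,\xi)+z\|\ph_\Lambda\|^2=\sprod{\ph_0}{(H_0+z)\ph_0}+\sprod{\xi}{(u_\Lambda^{-1}-c_\Lambda G_\Lambda)\xi}.
\end{equation}

Consider first $k_F=0$, where we write $q_P$ for $h_P$ and $H_f=\dG(k^2)$. Normal ordering and dominated convergence turn \eqref{square} into
\begin{equation}\label{TMS}
q_P(\ph)+z\|\ph\|^2=\sprod{\ph_0}{(H_0+z)\ph_0}+\sprod{\xi}{\Phi(z)\xi},\qquad\Phi=\Phi_{\rm diag}+\Phi_{\rm off}.
\end{equation}
With $\kappa=2\pi^2m_r^{3/2}$ and $\alpha=m_r^{-1/2}/a$, and for $\xi$ with $n$ particles,
\begin{align*}
\Phi_{\rm diag}(z)&=\kappa\Big(\sqrt{z+H_f+(P-P_f)^2/(m+1)}-\alpha\Big),\\
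\sprod{\xi}{\Phi_{\rm off}(z)\xi}&=n\int\frac{\overline{\xi(l,\underline k)}\,\xi(k,\underline k)}{z+\underline k^2+k^2+l^2+(P'-k-l)^2/m}\dd k\dd l\dd\underline k,
\end{align*}
where $\underline k=(k_2,\dots,k_n)$ and $P'=P-k_2-\dots-k_n$. This is the TMS form at total momentum $P$. We use two standard facts about it, valid for each fixed particle number \cite[Sections 2.1 and 3]{MS}: $\ph$ determines $\xi$, and the last integral converges absolutely and defines a bounded form on $D(H_0^{1/4})$.

There is some freedom in \eqref{defh}. Suppose $G'_\Lambda$ is built like $G_\Lambda$, but with other values of $P$ and $z$, with a bounded set of modes omitted from $c_\Lambda^*$, or with $H_0$ replaced by a non-negative multiplication operator that differs from it by a bounded amount for each particle number. For each particle number the two resolvents then differ by $O((H_0+1)^{-3/2})$. Since $\int(k^2+1)^{-2}\dd k<\infty$, the vector $(G_\Lambda-G'_\Lambda)\xi$ converges in the form norm of $H_0$. Hence $G'_\Lambda$ leads to the same $\mathscr D$ and $\chi$ and, by \eqref{square}, to the same limit. Using one $G'_\Lambda$ for all $P$, we see that $h_P(\ph)$ is a polynomial in $P$ with leading term $P^2\|\ph\|^2/m$.

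Now let $k_F>0$. By scaling we may take $k_F=1/12$. Let $B$ be the open unit ball. We call the modes in $B$ \emph{soft} and write $\FF=\hh\otimes\FF_s$, where $\hh$ and $\FF_s$ are the Fock spaces over $L^2(\R^3\setminus B)$ and $L^2(B)$. Tensor products are graded. Let $N_h$ and $N_s$ be the two number operators, let $P_s$ and $H_s$ be $\dG(k)$ and $\dG(\omega)$ on $\FF_s$, and let $c_B=\int_Bc_k\dd k$. Omitting $B$ from $G'_\Lambda$ and fixing the soft momenta reduces \eqref{defh} to the case $k_F=0$. The result is
\begin{equation}\label{split}
h_P=\big(q_{P-P_s}-k_F^2N_h\big)+H_s-c_B^*\chi-\chi^*c_B.
\end{equation}
Here $q$ and $\chi$ are restricted to $\hh$, regarded as a subspace of the Fock space for $k_F=0$. The operator $\chi$ leaves $\hh$ invariant because $G'_\Lambda$ commutes with the projection $1_\hh$. We show in Section~\ref{sec3} that the right side of \eqref{split} is closed and semibounded on its natural domain, with $\mathscr D$ as a core.

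The first term in \eqref{split} describes what we call the \emph{core}. The infrared analysis uses only the following properties of it. Let $d\ge2$, $0<k_F<1$ and $0<\gamma\le1/4$. Let $\hh$ be a Hilbert space, graded by an integer-valued charge $Q_0$, with a unitary representation of $O(d)$ that commutes with $Q_0$.

\begin{enumerate}[label=(H\arabic*)]
\item $K_0(P)=K_0(0)+P\cdot J+P^2W$, with $0\le W\le1/\gamma$, are closed forms on a common dense domain. They commute with $Q_0$, are covariant under $O(d)$, and $\inf_P\inf\sigma(K_0(P))=0$.
\item In each sector $\{Q_0=j\}$, the second min-max value of $K_0(0)$ is at least $\gamma$, and the bottom $e^j(P)$ of the spectrum of $K_0(P)$ obeys
$$
e^j(P)\ge\min\{e^j(0)+\gamma P^2,\gamma\}-g.
$$
Only finitely many $j$ have $e^j(0)<\gamma$. (Min-max values that do not exist count as $+\infty$.)
\item $\chi$ is an $O(d)$-invariant form, independent of $P$, that lowers $Q_0$ by one, and for all $P$
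$$
\|(K_0(P)+1)^{-1/2}\chi(K_0(P)+1)^{-1/2}\|\le g.
$$
\end{enumerate}
If $e^j(0)<\gamma$, we denote the corresponding normalized eigenvector of $K_0(0)$ by $\psi_j$.

\begin{theorem}\label{IR}
There are $g_0,C>0$, depending only on $d$, $k_F$ and $\gamma$, such that under \textup{(H1)--(H3)} with $0<g\le g_0$ the operators
\begin{equation}\label{abstractH}
H(P)=K_0(P-P_s)+H_s-c_B^*\chi-\chi^*c_B
\end{equation}
in $\hh\otimes\FF_s$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item The bottom $E$ of the spectrum of $H(P)$ in the sector of total charge $j$ does not depend on $P$ or $j$. It is an eigenvalue of $H(0)$, but not of $H(P)$ for $P\ne0$.
\item If $\Psi$ is a normalized ground state of charge $j$, then $e^j(0)\le Cg^2$ and $|\sprod{\psi_j\otimes\Omega}{\Psi}|^2\ge1-Cg^2$. In particular, each sector contains at most one ground state.
\end{enumerate}
\end{theorem}

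It is essential that (H3) does not ask $\chi$ to be small. For small $a>0$ the vector $\chi\psi_1$ has norm of order $a^{-1/2}$, and yet (H3) holds with $g=O(a^{1/2})$.

To prove Theorem~\ref{IR} we add the soft modes in shells that shrink geometrically towards the Fermi sphere. This scheme is borrowed from Pizzo's work on the Nelson model \cite{Pizzo}, and the final pull-through argument goes back to Fr\"ohlich \cite{Froehlich}. The difficulty here is that every shell is a perturbation of relative size $O(g)$, with no decay. We obtain decay by following two quantities through the induction: the low-energy matrix elements of $\chi$, and those of the second order operator that scatters a soft fermion. The latter are small unless the momentum transfer is small, and small transfers occupy only a small part of the Fermi sphere.

\section{Analysis of the core}\label{sec3}

The shift of variables, the reduction to the odd part of the kernel and the idea of a weight that vanishes like $k^2$ in the next proof are taken from \cite{MS}. The new point is that the bound vanishes together with $H_f$.

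\begin{prop}\label{off}
For $m\ge1$, $z>0$ and any number of particles, $\Phi_{\rm off}(z)\ge-\frac56\kappa\big(\sqrt{z+H_f}-\sqrt z\big)$. Consequently,
\begin{equation}\label{Philow}
\Phi(z)\ge\tfrac16\kappa\big(\sqrt{z+H_f}-\sqrt z\big)+\kappa(\sqrt z-\alpha).
\end{equation}
\end{prop}

\begin{proof}
Fix $\underline k$ and let $v=P'/(m+2)$, $s=k-v$, $s'=l-v$. The denominator in $\Phi_{\rm off}$ equals
$$
D=z+\underline k^2+(m+2)v^2+(s^2+s'^2)/m_r+2s\cdot s'/m.
$$
We write $1/D=\int_0^\infty e^{-tD}\dd t$ and $e^{-2ts\cdot s'/m}=\cosh(2ts\cdot s'/m)-\sinh(2ts\cdot s'/m)$. The $\cosh$ is a positive definite kernel and may be dropped. To the $\sinh$ we apply Lemma~\ref{gauss}, after scaling all momenta by $\sqrt t$. Since $|\xi|^2$ is symmetric, we get
$$
\Phi_{\rm off}(z)\ge-\frac56\int_0^\infty\Big(\frac{\pi m_r}{t}\Big)^{3/2}e^{-t(z+H_f)}\sum_{i=1}^n\big(e^{tk_i^2}-1\big)\dd t.
$$
The sum is at most $e^{tH_f}-1$, and $\int_0^\infty t^{-3/2}(e^{-tz}-e^{-ty})\dd t=2\sqrt\pi(\sqrt y-\sqrt z)$.
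\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}]
By \eqref{TMS} and \eqref{Philow} with large $z$, the form $q_P$ is closed for each particle number. For $z=\alpha^2=E_B$ the same formulas give $q_P+E_B\ge0$.
\end{proof}

From now on $q=q_P$ is the direct sum of these closed forms, restricted to $\hh$, and $k_F=1/12$. Note that $H_f\ge N_h$ on $\hh$. Since $m_r\ge1/2$, we have $\kappa/(48\pi^2)=m_r^{3/2}/24\ge2k_F^2$.

\begin{lemma}\label{lmcore}
If $5\sqrt z-6\alpha\ge1$, then $q+z\ge4k_F^2N_h$. If $a>0$, then $q+E_B\ge2k_F^2(N_h-1)$.
\end{lemma}

\begin{proof}
For $y>0$ we have $\int_{|k|>1}k^{-2}(k^2+y)^{-1}\dd k\le2\pi^2(y+1)^{-1/2}$. The Cauchy-Schwarz inequality with weight $k^2$ in the annihilated momentum, together with $H_0\ge H_f$, therefore gives
\begin{equation}\label{Gstar}
\|(z+H_f+1)^{1/4}G^*\psi\|^2\le2\pi^2\sprod{\psi}{H_f(H_f+z)^{-1}\psi},\qquad\psi\in\hh.
\end{equation}
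Let $\ph=\ph_0+G\xi\in\hh$ have $N\ge1$ particles, and let $I=\sprod{\xi}{(z+H_f+1)^{-1/2}\xi}$. By \eqref{Gstar} and duality, $\|1_\hh G\xi\|^2\le2\pi^2I$, so that
$$
\|\ph\|^2\le2\|1_\hh\ph_0\|^2+4\pi^2I.
$$
The first term on the right of \eqref{TMS} is at least $N\|1_\hh\ph_0\|^2$. For the second we use \eqref{Philow} and $H_f\ge N-1$ on $\xi$. If $5\sqrt z-6\alpha\ge1$, then $\Phi(z)\ge\frac\kappa6\sqrt{z+H_f+1}$, which gives at least $\kappa NI/6$. If $a>0$ and $z=E_B$, then $\Phi(z)\ge\frac\kappa{12}H_f(z+H_f+1)^{-1/2}$, which gives at least $\kappa(N-1)I/12$.
\end{proof}

For $\sqrt z>\alpha$, \eqref{TMS} and \eqref{Philow} also imply
\begin{equation}\label{chibound}
\kappa(\sqrt z-\alpha)\|\chi\ph\|^2\le q(\ph)+z\|\ph\|^2.
\end{equation}
By Lemma~\ref{lmcore} the form $q-k_F^2N_h$ is closed and semibounded. By \eqref{chibound} and the boundedness of $c_B$, the last two terms of \eqref{split} are infinitesimally form bounded. This completes the construction of $H(P)$ for all $1/a\in\R$.

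\begin{prop}\label{hyp}
Let $m\ge1$. There are $\gamma,C>0$ such that, for small $|a|\neq0$, the form $K_0(P)=q_P-k_F^2N_h+\mathrm{const}$ and $\chi$ satisfy \textup{(H1)--(H3)} with $Q_0=N_h$ and $g=C|a|^{1/2}$. The only sector with $e^j(0)<\gamma$ is $j=0$ if $a<0$, and $j=1$ if $a>0$. In the latter case $|\sprod{\Psi_{\rm mol}}{\psi_1\otimes\Omega}|^2\ge1-Ca^3$.
\end{prop}

\begin{proof}
The form $q_P$ is a polynomial in $P$ on finite particle vectors and is bounded below uniformly in $P$. The identity $q_{P+p}+q_{P-p}=2q_P+2p^2/m$ thus shows that its domain is independent of $P$. This gives (H1), with the appropriate constant.

\emph{The case $a<0$.} We may let $z\downarrow0$ in Lemma~\ref{lmcore} and in \eqref{chibound}. Then $K_0=q-k_F^2N_h\ge\frac34q$ satisfies $K_0\ge3k_F^2N_h$ and $\chi^*\chi\le C|a|K_0$. On the vacuum, $K_0(P)=P^2/m$. This proves (H2) and (H3).

\emph{The case $a>0$.} Let $z=E_B$ and $\hat q=q+E_B$. For one fermion, and without the restriction to $\hh$, $q_P-P^2/(m+1)$ is the form of a one-center point interaction. Its spectrum is $\{-E_B\}\cup[0,\infty)$, and at $P=0$ its normalized ground state $\psi_B$ is proportional to $(k^2+a^{-2})^{-1}$ \cite[Chapter I.1]{AGHH}. So on $\{N_h=1\}$,
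\begin{equation}\label{onebody}
\hat q_P\ge P^2/(m+1),\qquad\hat q_0(\ph)\ge E_B\big(\|\ph\|^2-|\sprod{\psi_B}{\ph}|^2\big).
\end{equation}
The trial function $\ph=1_{\R^3\setminus B}\,(k^2/m_r+E_B)^{-1}$ has $\|\ph\|^2\ge a/C$ and, by \eqref{TMS},
$$
\hat q_0(\ph)=\int_B(k^2/m_r+E_B)^{-1}\dd k\le Ca^2.
$$
Hence the infimum of $\hat q_0$ on $\{N_h=1\}$ lies in $[0,Ca]$, and so does the infimum $e_*$ over all $P$. We set
$$
K_0=\hat q-k_F^2(N_h-1)-e_*.
$$
By Lemma~\ref{lmcore}, $K_0\ge k_F^2-Ca$ on $\{N_h\ne1\}$, and $\hat q\le2(K_0+1)$. Together with \eqref{onebody} this proves (H2) and $|\sprod{\psi_B}{\psi_1}|^2\ge1-Ca^3$. Since $\|1_B\psi_B\|^2\le Ca^3$, the claim about $\Psi_{\rm mol}$ follows.

To prove (H3), let $\ph=\ph_0+G\xi$ and $\ph'=\ph_0'+G\xi'$ be vectors in $\hh$ on which $\hat q+1$ is at most one. From \eqref{chibound} with $4E_B$ in place of $z$ we get $\|\xi\|,\|\xi'\|\le Ca^{-1/2}$, and from \eqref{TMS} we get $\|\ph_0'\|\le Ca$. Moreover,
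$$
H_f(H_f+z)^{-1}\le2z^{-1/2}\big(\sqrt{z+H_f}-\sqrt z\big)\le Ca\,\Phi(z),
$$
so that $\|G^*\xi\|\le Ca$ by \eqref{Gstar}. Therefore
$$
|\sprod{\ph'}{\chi\ph}|\le|\sprod{\ph_0'}{\xi}|+|\sprod{\xi'}{G^*\xi}|\le Ca^{1/2}.\qedhere
$$
\end{proof}

\section{Infrared analysis}\label{sec4}

In this section we prove Theorem~\ref{IR}. Constants $C$ depend only on $d$, $k_F$ and $\gamma$. We will fix small numbers $\theta$ and then $\rho$, depending on the same data, with $\theta\le k_F^2/16$ and $\rho\le\gamma\theta/2$. Constants $C_\rho$ may depend on $\rho$ as well. The number $g_0$ is chosen last.

\subsection{Cutoff Hamiltonians and the induction hypothesis}

The interaction in \eqref{abstractH} equals $\int_B(b_k^*\chi_k+\chi_k^*b_k)\dd k$, where $\chi_k=-\chi$ for $|k|>k_F$ and $\chi_k=\chi^*$ for $|k|<k_F$. We also consider versions of $H(P)$ that contain only the modes in a radial set $M\subset B$, with a radial dispersion $\omega'$ such that $\omega\le\omega'\le1$. We take the direct integral over $P$ and use the momentum $p=P-P_s$ of the core as a variable. This gives the operator
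\begin{equation}\label{HM}
K_0+\dG(\omega')+V_M,\qquad V_M=V_M^++(V_M^+)^*,\qquad V_M^+=\int_Mb_k^*A_k\dd k,
\end{equation}
in $L^2(\R^d;\hh)\otimes\FF(L^2(M))$. Here $K_0=\int^\oplus K_0(p)\dd p$ and $A_k=\chi_k\tau_k$, where $\tau_k$ lowers $p$ by $k$. The letter $K$ will always stand for an operator \eqref{HM} minus the bottom of its spectrum, and $K(P)\ge0$ for its fibers. The forms $K(P)$ depend continuously on $P$, so the norm bounds below hold in every fiber.

\begin{lemma}\label{crude}
For $S\subset M$ we have $\|(K_0+1)^{-1/2}V_S^+(K_0+1)^{-1/2}\|\le Cg|S|^{1/2}$. Moreover, $K_0+1\le2(K+1)$, and there is $\eps=Cg$ such that
\begin{equation}\label{UV}
\|(K+1)^{-1/2}A(K+1)^{-1/2}\|\le\eps\qquad\text{for }A\in\{\chi\tau_k,\chi^*\tau_k\},\ |k|\le1.
\end{equation}
\end{lemma}

\begin{proof}
By (H1), $K_0(p+k)\le K_0(p+k)+K_0(p-k)\le2K_0(p)+2k^2/\gamma$. So $K_0(p)+1$ and $K_0(p')+1$ are comparable when $|p-p'|$ is bounded. In a fiber, $V_S^+$ is a sum of two terms of the form $b^*(f)\chi$ or $b^*(f)\chi^*$, and $\|b^*(f)\|\le|S|^{1/2}$ by the anticommutation relations. For $y\in\Z^d$, let $1_y$ project onto $P-P_s\in y+[0,1)^d$. The block $1_{y'}V_S^+1_y$ vanishes unless $|y-y'|_\infty\le1$. In that case we compare $K_0+1$ on both sides with $K_0(y)+1$, which commutes with $b^*(f)$, and use (H3). This proves the first claim. It shows that \eqref{HM} is a closed form, bounded below by $K_0-Cg(K_0+1)$. The bottom of its spectrum is at most $0$, and the other claims follow.
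\end{proof}

Let $\sigma_n=\rho^n$. We use the following choices in \eqref{HM}:
$$
K_n:\ M=\{\omega\ge\sigma_n\},\ \omega'=\omega;\qquad\Kt_n:\ M=B,\ \omega'=\max\{\omega,\sigma_n\};\qquad K_\infty:\ M=B,\ \omega'=\omega.
$$
For $n=0$ there are no modes, so the notation is consistent. The subtracted energies are $E_n$, $\widetilde E_n$ and $E$. We have $\widetilde E_n\ge E$. Since $|\{\omega<\sigma\}|\le C\sigma$, Lemma~\ref{crude} shows that $E_n\to E$.

Let $\mathscr A=\{\chi\tau_k,\chi^*\tau_k:k_F/2\le|k|\le1\}$. This set is closed under adjoints. We define
\begin{align*}
x_K(\lambda)&=\sup_{A\in\mathscr A}\lambda^2\|(K+\lambda)^{-1}A(K+\lambda)^{-1}\|,\\
t_K(\lambda,\mu)&=\sup_{A,A'}\lambda\|(K+\lambda)^{-1/2}A(K+\mu)^{-1}A'(K+\lambda)^{-1/2}\|,
\end{align*}
where the second supremum is over the pairs in $\mathscr A$ whose momenta obey $|k+k'|^2\ge4\mu$. Note that $x_K$ is non-decreasing. The modes with $|k|<k_F/2$, which $\mathscr A$ leaves out, have $\omega\ge\rho$. Whenever they occur below, all energy parameters are at least $\rho$, and the required bounds, which have constants $C_\rho$, follow from \eqref{UV} alone.

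\begin{prop}\label{ind}
Let $\delta=1/80$. For suitable $\theta$, $\rho$, $g_0$, and for all $n\ge0$ and $\sigma_n\le\lambda\le\mu\le1$, the following holds.
\begin{enumerate}[label=(\alph*)]
\item $x_K(\lambda)\le\eps\,\sigma_n^{-\delta}\lambda^{1/2+5\delta}$ for $K=K_n$ and $K=\Kt_n$.
\item $t_{K_n}(\lambda,\mu)\le\eps^{3/2}\sigma_n^{-\delta}(\lambda/\mu)^{1/2}$.
\item In each charge sector, the second min-max value of $K_n(0)$ is at least $\gamma\sigma_n$, and the bottom $e_n(P)$ of the spectrum of $K_n(P)$ obeys
$$
e_n(P)\ge\min\big\{e_n(0)+\tfrac12\gamma P^2,\ \tfrac12\gamma\theta\sigma_n\big\}.
$$
\end{enumerate}
\end{prop}

For $n=0$, (a) and (b) follow from \eqref{UV}. The factor $\sigma_n^{-\delta}$ allows us to lose a constant independent of $\rho$ in every step. The next lemma removes this factor again.

\begin{lemma}\label{unif}
Assume that \textup{(a)} holds up to $n$. Then for $K=K_n$ and $K=\Kt_n$,
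\begin{equation}\label{xunif}
x_K(\lambda)\le C_\rho\eps\lambda^{1/2+\delta}
\end{equation}
if $\sigma_{n+1}\le\lambda\le1$. If \textup{(a)} holds for all $n$, then $K_\infty$ satisfies \eqref{xunif} for $0<\lambda\le1$.
\end{lemma}

\begin{proof}
By monotonicity we may assume $\lambda\ge\sigma_n$. If $\lambda^4\le\sigma_n$, we use (a). Otherwise, and in the case of $K_\infty$, let $l$ be the first index with $\sigma_l\le\lambda^4$. Then $K+\lambda=L+V_S+\Delta$, where $S\subset\{\omega<\sigma_l\}$, $L$ is $K_l+\lambda$ plus the free energy of the modes in $S$, and $\Delta$ is a number. Lemma~\ref{crude} gives $|\Delta|\le C\eps\lambda^2$ and
$$
\|L^{-1/2}(V_S+\Delta)L^{-1/2}\|\le C\eps\lambda,\qquad\|L^{-1/2}AL^{-1/2}\|\le\eps/\lambda.
$$
By the Neumann series, $x_K(\lambda)\le x_{K_l}(\lambda)+C\eps^2\lambda$. Now apply (a) for $K_l$, using $\sigma_l\ge\rho\lambda^4$.
\end{proof}

\begin{lemma}\label{dyadic}
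Let $0<\lambda\le1$, $\mu=\lambda^{7/8}$, $\beta=6\delta$, $X\ge\eps$, $A\in\mathscr A$ and $R=(K+\lambda)^{-1}$. If $x_K(y)\le Xy^{1/2+\delta}$ on $[\lambda,1]$, then
\begin{align}
\|R^{1/2}AR^{1/2}\|&\le CX\lambda^{-1/2},\label{dy1}\\
\|\mu(K+\lambda+\mu)^{-1}(\lambda R)^{-\beta}R^{1/2}AR^{1/2}\|&\le CX\lambda^{-1/2}.\label{dy2}
\end{align}
If $x_K(y)\le Xy^{1/2+5\delta}$ on $[\lambda,1]$, then
\begin{equation}\label{dy3}
\|(\lambda R)^\beta R^{1/2}AR^{1/2}(\lambda R)^\beta\|\le CX\lambda^{5\delta-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y,y'$ run through the numbers $\lambda,2\lambda,4\lambda,\dots$ not exceeding $1$. Let $\Pi_y$ project onto $y\le K+\lambda<2y$, or onto $K+\lambda\ge y$ for the largest $y$. If neither index is the largest, then $\|\Pi_yA\Pi_{y'}\|\le9x_K(\max\{y,y'\})$. For the remaining blocks we use \eqref{UV}. Each of the three operators has the form $f(K+\lambda)A\tilde f(K+\lambda)$, with $f$ and $\tilde f$ decaying at least like $y^{-1/2}$ beyond the largest index. Its norm is thus at most
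$$
CX\sum_{y,y'}f(y)\tilde f(y')\max\{y,y'\}^{1/2+\delta},
$$
with $5\delta$ in place of $\delta$ in the case of \eqref{dy3}. These are geometric sums, and \eqref{dy1} and \eqref{dy3} follow at once, the latter because $\beta>5\delta$. In \eqref{dy2} the terms with $y\le y'$ give $CX\lambda^{-1/2}$. Those with $y>y'$ give $CX\lambda^{-1/2}$ times
$$
\sum_y\min\{1,\mu/y\}(y/\lambda)^\beta y^\delta\le C\lambda^{-6\delta}\mu^{7\delta}\le C.\qedhere
$$
\end{proof}

\subsection{The induction step for (a) and (b)}

Assume Proposition~\ref{ind} up to $n$, and write $K=K_n$ and $\sigma=\sigma_{n+1}$. An \emph{extension} of $K_n$ is an operator $K'$ obtained by adding a set $S\subset\{\omega<\sigma_n\}$ of modes with $\sigma\le\omega'\le\sigma_n$. The operators $K_{n+1}$, $\Kt_n$ and $\Kt_{n+1}$ are extensions of $K_n$. We have
$$
K'=K+H_S+V_S+\Delta,\qquad\sigma N\le H_S\le\sigma_nN,
$$
where $N$ and $H_S$ are the number and the free energy of the added particles. The constant $\Delta$ is non-negative by the variational principle. Throughout, $\sigma\le\lambda\le\mu\le1$ and
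$$
\lambda_N=\lambda+\sigma N,\qquad L_\lambda=K+H_S+\Delta+\lambda\ge K+\lambda_N,\qquad Y_\lambda=L_\lambda^{-1/2}V_SL_\lambda^{-1/2}.
$$
Let $T_k$ be operators on the space of $K$. Between the sectors with $N$ and $N+1$ added particles,
\begin{equation}\label{number}
\Big\|\int_Sb_k^*T_k\dd k\Big\|^2,\ \Big\|\int_ST_kb_k\dd k\Big\|^2\le(N+1)\int_S\|T_k\|^2\dd k.
\end{equation}
This remains true, with the supremum of the norms, if $T_k$ depends on the momenta of the other $N$ particles. Recall that $|S|\le C_\rho\sigma$.

\medskip\noindent\emph{Step 1. Bounds for $K$ down to the scale $\sigma$.} By \eqref{xunif} and \eqref{dy1},
\begin{equation}\label{marg}
\|(K+\lambda)^{-1/2}A(K+\lambda)^{-1/2}\|\le C_\rho\eps\lambda^{-1/2}.
\end{equation}
We claim that, with $X=C\eps\sigma_n^{-\delta}$ and $\Theta=C\eps^{3/2}\sigma_n^{-\delta}$,
\begin{equation}\label{ext}
x_K(\lambda)\le X\lambda^{1/2+5\delta},\qquad t_K(\lambda,\mu)\le\Theta(\lambda/\mu)^{1/2}.
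\end{equation}
Only $\lambda<\sigma_n$ needs proof. Let $\Pi$ project onto total momenta with $P^2\ge\theta\sigma_n$. The operator $(K+\sigma_n)(K+\lambda)^{-1}$ is bounded by $\sigma_n/\lambda$, and by (c) it is bounded by $C$ on the range of $\Pi$. Each $A\in\mathscr A$ changes $P$ by at least $2\sqrt\theta$, so $(1-\Pi)A(1-\Pi)=0$. Hence
$$
x_K(\lambda)\le C(\lambda/\sigma_n)\,x_K(\sigma_n).
$$
For $\mu\ge\sigma_n$ the same reasoning gives $t_K(\lambda,\mu)\le C(\lambda/\sigma_n)^{1/2}t_K(\sigma_n,\mu)$. For $\mu<\sigma_n$ we have $\lambda/\mu\ge\rho$, and \eqref{marg} gives $t_K\le C_\rho\eps^2\le\eps^{3/2}\rho^{1/2}$. This proves \eqref{ext}.

\medskip\noindent\emph{Step 2. The form bound.} Between the sectors $N$ and $N+1$,
\begin{equation}\label{Ybound}
\|Y_\lambda\|\le C_\rho\eps\big(\sigma(N+1)/\lambda_N\big)^{1/2}\le C_\rho\eps.
\end{equation}
For $\lambda_N\le1$ this follows from \eqref{number} and from \eqref{marg} at $\lambda_N$. For $\lambda_N>1$ it follows from Lemma~\ref{crude}, because $\sigma(N+1)/\lambda_N\ge\sigma$. The bound also holds with $\Delta$ omitted from $L_\lambda$. Therefore, with $\eps'=C_\rho\eps$,
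\begin{equation}\label{form}
\pm V_S\le\eps'(K+H_S+\sigma),\qquad0\le\Delta\le\eps'\sigma,\qquad(K'+\lambda)^{-1}\le2L_\lambda^{-1}.
\end{equation}

\medskip\noindent\emph{Step 3. Proof of \textup{(b)}.} Let $T(y)=A(K+\mu+y)^{-1}A'$ for $0\le y\le C_\rho\lambda_N$, and let $s_N=\min\{\lambda_N,\mu\}$. By \eqref{marg},
\begin{equation}\label{mixed}
\|(K+\lambda_N)^{-1/2}A(K+\mu)^{-1/2}\|\le C_\rho\eps s_N^{-1/2}.
\end{equation}
Since $y/(y+\mu)\le C_\rho s_N/\mu$, the resolvent identity shows that $T(y)-T(0)$, placed between two factors $(K+\lambda_N)^{-1/2}$, has norm at most $C_\rho\eps^2/\mu$. With \eqref{ext} we obtain
\begin{equation}\label{Ty}
\lambda\|(K+\lambda_N)^{-1/2}T(y)(K+\lambda_N)^{-1/2}\|\le
\begin{cases}2\Theta(\lambda/\mu)^{1/2}&\text{if }|k+k'|^2\ge4\mu,\\C_\rho\eps^2&\text{always.}\end{cases}
\end{equation}
Now we insert
$$
(K'+\mu)^{-1}=L_\mu^{-1}-L_\mu^{-1/2}Y_\mu(1+Y_\mu)^{-1}L_\mu^{-1/2}
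$$
into the definition of $t_{K'}$. By \eqref{form}, the outer resolvents may be replaced by $L_\lambda^{-1/2}$ at the cost of a factor $2$. The first term is covered by \eqref{Ty} with $y=H_S+\Delta$. For the second we use \eqref{mixed}, \eqref{Ybound} and $\sigma(N+1)/(\mu+\sigma N)\le s_N/\mu$. They give
$$
\|L_\lambda^{-1/2}AL_\mu^{-1/2}Y_\mu\|\le C_\rho\eps^2\mu^{-1/2},\qquad\|L_\mu^{-1/2}A'L_\lambda^{-1/2}\|\le C_\rho\eps\lambda^{-1/2}.
$$
So $t_{K'}(\lambda,\mu)\le(4\Theta+C_\rho\eps^3)(\lambda/\mu)^{1/2}\le5\Theta(\lambda/\mu)^{1/2}$. The constant in $\Theta$ does not depend on $\rho$. Thus (b) holds for $n+1$ if $\rho$ is small enough.

\medskip\noindent\emph{Step 4. Proof of \textup{(a)}.} Let $\mu=\lambda^{7/8}$, so that $(\lambda/\mu)^{1/2}=\lambda^{5\delta}$. We write $L=L_\lambda$, $Y=Y_\lambda$ and
$$
\ell=\lambda L^{-1},\qquad F=\mu(L+\mu)^{-1},\qquad w=(\lambda_N/\lambda)^{1/2},\qquad\Gamma=\lambda^{1/2}L^{-1/2}AL^{-1/2}.
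$$
With $U=(1+Y)^{-1}\ell^{1/2}$,
$$
\lambda^2(K'+\lambda)^{-1}A(K'+\lambda)^{-1}=\lambda^{1/2}U^*\Gamma U.
$$
We have $w\ell^{1/2}\le1$, and $\|wYw^{-1}\|\le C_\rho\eps$ because $\lambda_{N+1}\le2\lambda_N$. Hence $\|wU\|\le2$. From $U=\ell^{1/2}-YU$ we get the decomposition
$$
U=U_1+U_2,\qquad U_1=\ell^{1/2}-FYU,\qquad U_2=-(1-F)YU.
$$

In a decreasing function of $L$ we may replace $L$ by $K+\lambda$ for an upper bound. So \eqref{number}, \eqref{xunif} and \eqref{dy2} give $\|\ell^{-\beta}FYw^{-1}\|\le C_\rho\eps$, and hence $\|\ell^{-\beta}U_1\|\le2$. By \eqref{ext} and \eqref{dy3},
\begin{equation}\label{U11}
\|U_1^*\Gamma U_1\|\le4\|\ell^\beta\Gamma\ell^\beta\|\le CX\lambda^{5\delta}.
\end{equation}
Next, $(1-F)L^{-1/2}\le(K+\mu)^{-1/2}$, so \eqref{marg} at $\mu$ gives
\begin{equation}\label{U22}
\|U_2^*\Gamma U_2\|\le C_\rho\eps^3(\lambda/\mu)^{1/2}.
\end{equation}

The mixed terms are where $d\ge2$ is needed. We have
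$$
\|U_2^*\Gamma U_1\|\le4\lambda^{1/2}\|w^{-1}L^{-1/2}V_S(L+\mu)^{-1}AL^{-1/2}\|.
$$
Moving the annihilation operators to the right gives, with $y=H_S+\Delta+\lambda$,
$$
V_S(L+\mu)^{-1}A=\int_S\Big(b_q^*A_q(K+\mu+y)^{-1}A-A_q^*(K+\mu+y+\omega'(q))^{-1}A\,b_q\Big)\dd q.
$$
Let $k$ be the momentum of $A$. The first bound in \eqref{Ty} applies unless $q$ lies within distance $2\sqrt\mu$ of $k$ or $-k$. In polar coordinates, one sees that these $q\in S$ have measure at most $C\sigma_n\mu^{(d-1)/2}\le C_\rho\sigma\mu^{1/2}$. Using \eqref{number} and $w^2\ge\sigma(N+1)/\lambda$, we conclude that
\begin{equation}\label{U12}
\|U_2^*\Gamma U_1\|\le C_\rho\big(\Theta(\lambda/\mu)^{1/2}+\eps^2\mu^{1/4}\big)\le C_\rho\Theta\lambda^{5\delta}.
\end{equation}
The same bound holds for $U_1^*\Gamma U_2$, by taking adjoints. Adding \eqref{U11}--\eqref{U12}, we find
$$
x_{K'}(\lambda)\le(C+C_\rho\eps^{1/2})\,\eps\,\sigma_n^{-\delta}\lambda^{1/2+5\delta}.
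$$
We fix $\rho$ so small that $C\rho^\delta\le1/2$ and that Step~3 applies. For small $g$ this proves (a) for $n+1$.

\subsection{The dispersion relation}

By \eqref{form}, one shell could change the effective mass by a fixed small factor, which is not good enough for (c). We control the accumulated change by means of the operators $\Kt_n$, which differ from each other only through the number of very soft particles.

\begin{lemma}\label{pull}
Let $K=\Kt_n$ or $K=K_\infty$, and assume the corresponding hypothesis of Lemma~\ref{unif}. Let $\ph$ be a normalized eigenvector of $K(P)$ with eigenvalue $e\le\frac12\inf\omega'$. Then for almost all $k\in B$,
$$
\|b_k\ph\|\le C_\rho\eps\,\omega'(k)^{\delta-1/2},\qquad|\sprod{b_k\ph}{\chi_k\ph}|\le C_\rho\eps^2.
$$
\end{lemma}

\begin{proof}
Let $N'$ count the particles with $\omega'\ge s$, for some $s>0$. Then $\sprod{\ph}{N'\ph}<\infty$. For $f=\min\{N'+1,r\}^{1/2}$, Lemma~\ref{crude} shows that
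$$
\sprod{f\ph}{(K(P)-e)f\ph}=-\tfrac12\sprod{\ph}{[f,[f,V_B]]\ph}
$$
is bounded uniformly in $r$. Hence $(N'+1)^{1/2}\ph$ lies in the form domain, and so does $b_k\ph$ for almost all $k$. Testing the eigenvalue equation against vectors $b^*(v)\psi$ now gives the pull-through formula
$$
b_k\ph=-(K(P-k)+\lambda-e)^{-1}\chi_k\ph,\qquad\lambda=\omega'(k).
$$
Since $e\le\lambda/2$ and $\ph=(e+\lambda)(K(P)+\lambda)^{-1}\ph$, we get $\|b_k\ph\|\le3x_K(\lambda)/\lambda$. The first claim thus follows from \eqref{xunif}. The second follows in the same way from \eqref{dy1}.
\end{proof}

\begin{lemma}\label{band}
There is $\theta_0>0$, depending only on $\gamma$, with the following property. Let $\sigma>0$, fix a charge sector, and let $e(P)$ be the bottom of the spectrum of $K(P)$ in it. Suppose that $e(0)\le\gamma\sigma/2$ and that the second min-max value of $K(0)$ is at least $\gamma\sigma$. Then for $P^2\le\theta_0\sigma$, the number $e(P)$ is an eigenvalue, $e(P)\le\gamma\sigma$, and for some $\eta\in\R$,
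\begin{equation}\label{taylor}
|e(P)-e(0)-\eta P^2|\le C|P|^4/\sigma.
\end{equation}
If, for two such operators, the functions $e(P)-e(0)$ differ by at most $\zeta\sigma$ on this ball, where $\zeta\le\theta_0^2$, then their values of $\eta$ differ by at most $C\zeta^{1/2}$.
\end{lemma}

\begin{proof}
For a unit vector $v$ we have $K(tv)=K(0)+tJ_v+t^2W\ge0$. Taking $t=\pm\sqrt\sigma$ gives $\pm J_v\le C\sigma^{-1/2}(K(0)+\sigma)$. By analytic perturbation theory for forms \cite[Chapter VII, \S4]{Kato}, the simple eigenvalue $e(0)$ continues analytically to a disc $|t|^2\le4\theta_0\sigma$, on which it is bounded by $\gamma\sigma$. For real $t$ it remains the lowest point of the spectrum. By $O(d)$-covariance it is even in $t$ and independent of $v$. Cauchy's estimates give \eqref{taylor}. For the last claim, take $P^2=\zeta^{1/2}\sigma$.
\end{proof}

We choose $\theta\le\theta_0/2$ so small that, by \eqref{taylor},
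\begin{equation}\label{local}
\eta\ge\tfrac34\gamma\quad\Longrightarrow\quad e(P)\ge e(0)+\tfrac12\gamma P^2\quad\text{for }P^2\le2\theta\sigma.
\end{equation}
This choice does not depend on $\rho$.

\begin{proof}[Proof of Proposition~\ref{ind}\,\textup{(c)}]
Fix a charge sector, and let first $n=0$. If $e_0(0)\ge\gamma\theta$ or $P^2\ge2\theta$, then (H2) gives $e_0(P)\ge\gamma\theta-g$. If $e_0(0)<\gamma\theta$, then Lemma~\ref{band} applies with $\sigma=1$. Comparing \eqref{taylor} with (H2) at $P^2=g^{1/2}$ gives
\begin{equation}\label{eta0}
\eta_0\ge\gamma-Cg^{1/2},
\end{equation}
and \eqref{local} completes the case $n=0$.

Now assume the proposition up to $n$. Let $l\le n$ and let $K'$ be an extension of $K_l$. The operator $K_l+H_S$ equals $K_l$ on $\{N=0\}$ and is at least $\sigma_{l+1}$ on $\{N\ge1\}$. By \eqref{form} and the min-max principle, the second min-max value of $K'(0)$ is at least $(1-2\eps')\sigma_{l+1}\ge\gamma\sigma_{l+1}$, and the bottom $e'(P)$ of the spectrum of $K'(P)$ obeys
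\begin{equation}\label{compare}
\min\{e_l(P),\sigma_{l+1}\}-2\eps'\sigma_{l+1}\le e'(P)\le e_l(P)+\eps'\sigma_{l+1}.
\end{equation}
If $e_n(0)\ge\gamma\theta\sigma_{n+1}$ or $P^2\ge2\theta\sigma_{n+1}$, then $e_n(P)\ge\gamma\theta\sigma_{n+1}$ by (c). So $e_{n+1}(P)\ge\frac12\gamma\theta\sigma_{n+1}$ by \eqref{compare}.

It remains to treat $e_n(0)<\gamma\theta\sigma_{n+1}$ and $P^2<2\theta\sigma_{n+1}$. By \eqref{compare} and downward induction, $e_l(0)<\gamma\theta\sigma_{l+1}$ for all $l\le n$. Hence Lemma~\ref{band} applies, with $\sigma=\sigma_{l+1}$, to $K_l$ and to all its extensions. Let $\eta_l$ and $\tilde\eta_l$ be the coefficients for $K_l$ and $\Kt_l$. By \eqref{compare},
\begin{equation}\label{eta1}
|\eta_{n+1}-\eta_n|+|\eta_n-\tilde\eta_n|+|\tilde\eta_0-\eta_0|\le C_\rho\eps^{1/2}.
\end{equation}
Let $l<n$, and let $N_l$ count the particles with $\omega<\sigma_l$. Then
$$
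0\le(\Kt_l+\widetilde E_l)-(\Kt_{l+1}+\widetilde E_{l+1})\le\sigma_lN_l.
$$
For $P^2\le\theta_0\sigma_{l+1}$, Lemma~\ref{pull} shows that $N_l$ has expectation at most $C_\rho\eps^2\sigma_l^{2\delta}$ in the lowest eigenvector of $\Kt_{l+1}(P)$ in our sector. We use this vector as a trial state for $\Kt_l(P)$. It follows that the two lowest eigenvalues differ by a constant, up to an error $C_\rho\eps^2\sigma_l^{1+2\delta}$. By Lemma~\ref{band},
$$
|\tilde\eta_{l+1}-\tilde\eta_l|\le C_\rho\eps\,\sigma_l^\delta.
$$
This is summable in $l$. Together with \eqref{eta0} and \eqref{eta1} it gives $\eta_{n+1}\ge\gamma-C_\rho\eps^{1/2}\ge\frac34\gamma$, uniformly in $n$. Now \eqref{local} completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{IR}}

\emph{The infimum is the same in all sectors.} Let $|k_0|=k_F$. In each sector, the vectors $\ph$ with finitely many soft particles, none of which has momentum in some neighborhood of $k_0$, are a form core for $H(P)$. Let $f$ be a normalized function supported in this neighborhood, either inside or outside the Fermi sphere. Then $b^*(f)\ph$ has the same norm and the same interaction energy as $\ph$, and its charge differs by $-1$ or $+1$, as we please. As the support of $f$ shrinks to $k_0$, its expectation of $H(P+k_0)$ tends to $\sprod{\ph}{H(P)\ph}$. Since $d\ge2$, finitely many such steps lead from any momentum and charge to any other.

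\medskip\noindent\emph{Proof of \textup{(ii)}.} Let $\ph$ be an eigenvector as in Lemma~\ref{pull}, with $P=0$ and charge $j$. Let $\mathcal E$ be its eigenvalue for the operator \eqref{HM}, before the subtraction. Since $\omega^{2\delta-1}$ is integrable on $B$, Lemma~\ref{pull} gives
$$
\sprod{\ph}{N_s\ph}\le C_\rho\eps^2,\qquad\sprod{\ph}{K_0(-P_s)\ph}\le\mathcal E+|\sprod{\ph}{V_B\ph}|\le\mathcal E+C_\rho\eps^2.
$$
Let $\Pi_j$ project onto $\psi_j\otimes\Omega$ if $e^j(0)<\gamma$, and let $\Pi_j=0$ otherwise. By (H2), $1-\Pi_j\le N_s+K_0(-P_s)/\gamma$ in the sector of charge $j$. Hence
\begin{equation}\label{overlap}
\|(1-\Pi_j)\ph\|^2\le C_\rho\eps^2+\mathcal E/\gamma.
\end{equation}
For a ground state of $H(0)$ we have $\mathcal E=E\le0$. As $K_0(-P_s)\ge e^j(0)\Pi_j$, this proves (ii).

\medskip\noindent\emph{Existence for $P=0$.} By Proposition~\ref{ind}\,(c) and $\inf\sigma(K_n)=0$, there is for each $n$ a sector with $e_n(0)<\gamma\theta\sigma_{n+1}$. By \eqref{compare} and Lemma~\ref{band}, $\Kt_{n+1}(0)$ has a normalized eigenvector $\ph_n$ in this sector with eigenvalue at most $\gamma\sigma_{n+1}$. The variational principle gives $\mathcal E\le E_n+\sigma_{n+1}$ for it. Thus $\sprod{\ph_n}{(H(0)-E)\ph_n}\to0$. By \eqref{overlap}, and because only finitely many $\Pi_j$ are non-zero, a subsequence of $(\ph_n)$ has a non-zero weak limit. The closed form $H(0)-E\ge0$ is weakly lower semicontinuous, so this limit is a ground state.

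\medskip\noindent\emph{Non-existence for $P\ne0$.} Suppose that $H(P)\ph=E\ph$ and $\|\ph\|=1$. By Lemma~\ref{pull}, $\sprod{\ph}{N_n\ph}\to0$ as $n\to\infty$. Since $\widetilde E_{n+1}\ge E$,
$$
\sprod{\ph}{\Kt_{n+1}(P)\ph}\le\sigma_{n+1}\sprod{\ph}{N_{n+1}\ph}=o(\sigma_{n+1}).
$$
On the other hand, as soon as $\theta\sigma_n\le P^2$, part (c) gives $K_n(P)\ge\frac12\gamma\theta\sigma_n\ge\sigma_{n+1}$. Then $\Kt_{n+1}(P)\ge\sigma_{n+1}/2$ by \eqref{compare}, which is a contradiction. \hfill$\square$

\section{Proofs of Theorems~\ref{theo1} and~\ref{theo3}}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{theo1}]
After scaling to $k_F=1/12$, the form \eqref{split} equals \eqref{abstractH} up to a constant. By Proposition~\ref{hyp}, Theorem~\ref{IR} applies with $g^2=C|a|$. The space of ground states is invariant under $Q$. By Theorem~\ref{IR}\,(ii) it is one-dimensional, of charge $0$ for $a<0$ and of charge $1$ for $a>0$. The bounds on the overlaps follow from $\psi_0=\Omega$ in the first case and from the last statement of Proposition~\ref{hyp} in the second. For $a>0$ the vector $\Omega$ is orthogonal to all ground states, so $Z=0$.
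\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo3}]
By scaling we may take $\Lambda=1$. Up to a constant, \eqref{two} is then of the form \eqref{abstractH} with $\hh=\mathbb C^2$, $Q_0=\operatorname{diag}(0,1)$ and
$$
K_0(P)=\operatorname{diag}\Big(\frac{P^2}m,\ \frac{P^2}{m+1}+\nu\Big)-\min\{0,\nu\},\qquad\chi=\begin{pmatrix}0&g\\0&0\end{pmatrix}.
$$
Hypotheses (H1)--(H3) hold with $\gamma=\min\{1/4,m,1/(m+1)\}$, for all $\nu\in\R$.

For $j=0,1$, let $I_j$ be the set of $\nu$ for which $H_\nu(0)$ has a ground state of charge $j$. By Theorem~\ref{IR}, no other charge occurs and
$$
I_0\cup I_1=\R,\qquad I_0\subset[-Cg^2,\infty),\qquad I_1\subset(-\infty,Cg^2].
$$
Both sets are closed. Indeed, if $I_j\ni\nu_n\to\nu$, the corresponding ground states form a minimizing sequence for $H_\nu(0)$. They have overlap close to one with the fixed vector $\psi_j\otimes\Omega$, so any weak limit point is a ground state. Since $\R$ is connected, there is a point $\nu_c\in I_0\cap I_1$.

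Let $\nu_j\in I_j$, and let $p_j$ be the squared norm of the second component of the ground state of charge $j$ at $\nu_j$. Then $p_0\le Cg^2$ and $p_1\ge1-Cg^2$. By the variational principle,
\begin{equation}\label{super}
E(\nu)\le E(\nu_j)+(\nu-\nu_j)p_j,\qquad\nu\in\R.
\end{equation}
Adding this for $(j,\nu)=(0,\nu_1)$ and $(1,\nu_0)$ gives $(\nu_1-\nu_0)(p_0-p_1)\ge0$, that is, $\nu_1\le\nu_0$. Hence $I_1=(-\infty,\nu_c]$ and $I_0=[\nu_c,\infty)$. The claims about $Z$ follow from Theorem~\ref{IR}\,(ii). Finally, \eqref{super} with $\nu_0=\nu_1=\nu_c$ shows that $E'(\nu_c-)\ge p_1$ and $E'(\nu_c+)\le p_0$.
\end{proof}

\appendix
\section{A Gaussian kernel estimate}

\begin{lemma}\label{gauss}
Let $m\ge1$ and $v\in\R^3$. The operator $\mathcal K$ in $L^2(\R^3)$ with kernel
$$
\mathcal K(k,l)=e^{-(m+2)v^2}e^{-(s^2+s'^2)/m_r}\sinh(2s\cdot s'/m),\qquad s=k-v,\quad s'=l-v,
$$
satisfies $\mathcal K\le\frac56(\pi m_r)^{3/2}\,h$, where $h(k)=1-e^{-k^2}$.
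\end{lemma}

\begin{proof}
Let $v$ point along the third axis, and set $\vartheta=2/m\le2$ and $y_i=\vartheta s_is_i'$. We have
\begin{align*}
\sinh(y_1+y_2+y_3)={}&\sinh y_1\cosh y_2\cosh y_3+\cosh y_1\sinh y_2\cosh y_3\\
&+\cosh y_1\cosh y_2\sinh y_3+\sinh y_1\sinh y_2\sinh y_3.
\end{align*}
This splits $h^{-1/2}\mathcal Kh^{-1/2}$ into four operators. By the power series, each is a sum of positive rank-one operators. They act in the four different subspaces of definite parity in $s_1$ and $s_2$. So the norm of their sum is at most the largest of their traces.

On the diagonal, $\sinh y\le y\cosh y$ shows that each of the four terms is at most $\vartheta s_i^2\cosh(\vartheta s^2)$ for some $i$. Since $2/m_r=2+\vartheta$, and since $\vartheta(1+e^{-2\vartheta s^2})$ increases with $\vartheta$,
$$
\vartheta e^{-2s^2/m_r}\cosh(\vartheta s^2)=\tfrac12e^{-2s^2}\vartheta\big(1+e^{-2\vartheta s^2}\big)\le e^{-2s^2}+e^{-6s^2}.
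$$
We expand $1/h=\sum_{j\ge0}e^{-jk^2}$ and use $m+2\ge3$. Each trace is then at most $\pi^{3/2}(J(2)+J(6))$, where, with $r_j=j/(c+j)$,
\begin{align*}
J(c)&=\pi^{-3/2}e^{-3v^2}\sum_{j\ge0}\int s_i^2e^{-cs^2-j(s+v)^2}\dd s\\
&=\sum_{j\ge0}(c+j)^{-3/2}\Big(\frac1{2(c+j)}+r_j^2v_i^2\Big)e^{-(3+cr_j)v^2}.
\end{align*}
For $0\le r\le1$ we have $r^2v^2e^{-(3+cr)v^2}\le r^2/(e(3+cr))\le r/(e(3+c))$. With $\zeta(p,c)=\sum_{j\ge0}(c+j)^{-p}$, it follows that
$$
J(c)\le\frac12\zeta(\tfrac52,c)+\frac{\zeta(\frac32,c)-c\,\zeta(\frac52,c)}{e(3+c)}.
$$
The values $\zeta(\frac32,2)=1.6123\ldots$, $\zeta(\frac52,2)=0.3414\ldots$, $\zeta(\frac32,6)=0.8519\ldots$ and $\zeta(\frac52,6)=0.0514\ldots$ give $J(2)<0.24$ and $J(6)<0.05$. Finally, $0.29<\frac56\,2^{-3/2}\le\frac56m_r^{3/2}$.
\end{proof}

\end{document}
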